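# Pointwise equidistribution along smooth curves in arbitrary homogeneous spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a semisimple group $H$ act on a finite-volume quotient $G/\Gamma$ of an arbitrary Lie group, and let $(a_t)$ be a diagonalizable flow in $H$. We prove that almost every point of a nondegenerate smooth curve in an $H$-orbit is Birkhoff generic for $(a_t)$. The same holds along any separated sequence of times. For analytic curves our nondegeneracy condition is also necessary. This solves four problems of Solan and Wieser and answers a question of Frączek, Shi and Ulcigrai. The main new step extends L. Yang's rigidity lemma for $\mathrm{SL}_2$-representations.

## 1. Introduction

### 1.1. Previous results

Let $\varphi$ be a nondegenerate analytic curve in $H$ and let $x\in G/\Gamma$. The curves $a_t\varphi(\cdot)x$ equidistribute as $t\to\infty$. Shah proved this for hyperbolic manifolds and for the flows of Diophantine approximation [S1, S3, S4]. L. Yang [LY] proved it for $\mathrm{SO}(n,1)$ inside an arbitrary $G$, and P. Yang [PY] for general $H$. Smooth curves are treated in [S2, SY1].

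These theorems average over the curve. Frączek, Shi and Ulcigrai [FSU, §2.1] asked whether, in Shah's settings, the orbit of almost every *individual* point equidistributes. Shi [Shi] proved this for certain unipotent subgroups in place of curves. Khalil [Kh] obtained convergence along a set of averaging lengths of upper density one.

The best result I know for nondegenerate curves is due to Solan and Wieser [SW]. They prove almost sure genericity under the following assumptions:

- the space is $\mathrm{SL}_d(\mathbb R)/\mathrm{SL}_d(\mathbb Z)$, or a congruence cover;
- $a_t=\operatorname{diag}(e^{t/m}I_m,e^{-t/(d-m)}I_{d-m})$, so the horospherical group is abelian;
- $\varphi$ is analytic and lies in no weakly constraining pencil and no partial flag subvariety (see §8).

In their section "Further research" they pose the problems of extending this to **(i)** non-abelian horospherical groups, **(ii)** smooth curves, **(iii)** arbitrary ambient Lie groups and lattices, and **(iv)** sequences of times. Recently Shah and P. Yang [SY2] treated the complementary case of affine subspaces, for $m=1$ and under Diophantine conditions.

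### 1.2. New results

Let $H$ be a connected semisimple Lie group, and let $a_t=\exp(tA)$, where $\operatorname{ad}A$ is diagonalizable over $\mathbb R$. Representations are real and finite-dimensional, and smooth means $C^\infty$.

For a representation $V$ put $V_\lambda=\{v:a_tv=2^{\lambda t}v\text{ for all }t\}$. Let $\pi_+$ be the projection onto $\bigoplus_{\lambda>0}V_\lambda$ with kernel $V^{\le0}=\bigoplus_{\lambda\le 0}V_\lambda$.

**Definition.** A smooth curve $\varphi:I\to H$ is *expanding* if the following holds for every representation $V$ with $V^H=0$. For almost every $s$, there is no $v\ne0$ such that $\pi_+(\varphi(\cdot)v)$ vanishes to infinite order at $s$.

For analytic curves this says that no $v\neq0$ has $\varphi(I)v\subset V^{\le0}$.

If an expanding curve exists, then $A$ projects nontrivially to every simple ideal of $\mathfrak h$, so $H$ has no compact factors. By Ratner's theorem [R2], every orbit closure $\overline{Hx}$ then carries a homogeneous probability measure $\mu_x$.

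**Theorem 1.** *Let $\varphi$ be a smooth expanding curve. Let $H\to G$ be a homomorphism of Lie groups, $\Gamma<G$ a lattice, and $x\in G/\Gamma$. Let $(t_n)$ be a real sequence with $\inf_n(t_{n+1}-t_n)>0$. Then for almost every $s$ and all $f\in C_c(G/\Gamma)$,*
$$
\lim_{N\to\infty}\frac1N\sum_{n\le N}f(a_{t_n}\varphi(s)x)=\lim_{T\to\infty}\frac1T\int_0^Tf(a_t\varphi(s)x)\,dt=\int f\,d\mu_x .
$$
*Conversely, if $\varphi$ is analytic and not expanding, there are $G,\Gamma,x$ for which no point $\varphi(s)x$ is generic for an $H$-invariant probability measure.*

This solves (i)–(iv) simultaneously. No arithmeticity is assumed, and the times may be any increasing sequence of integers, such as the primes or the squares. Here are three explicit cases.

**Corollary 2.** *Every curve satisfying the hypotheses of Solan and Wieser is expanding. Their theorem therefore holds for every homomorphism $\mathrm{SL}_d(\mathbb R)\to G$, every lattice in $G$ and every base point.*

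**Corollary 3.** *Let $M$ be a finite-volume, negatively curved locally symmetric manifold, for example a hyperbolic manifold. Let $\psi$ be an analytic curve in $T^1M$. Suppose that the forward endpoints of a lift of $\psi$ are not contained in the ideal boundary of a proper totally geodesic subspace. Then the geodesic ray of $\psi(s)$ equidistributes in $T^1M$ for almost every $s$.*

A smooth map into $\mathbb R^d$ is *nondegenerate* if, at almost every point, its partial derivatives of positive order span $\mathbb R^d$. Put $u(\xi)=\begin{pmatrix}1&\xi\\0&I_d\end{pmatrix}$.

**Corollary 4.** *Let $r_1,\dots,r_d>0$ have sum $1$, and put $a_t=\operatorname{diag}(e^t,e^{-r_1t},\dots,e^{-r_dt})$. Let $F$ be a smooth nondegenerate map from an open subset of a Euclidean space to $\mathbb R^d$, and let $(t_n)$ be as above. For almost every $z$, the lattices $a_{t_n}u(F(z))\mathbb Z^{d+1}$ equidistribute.*

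*In particular, let $0<\beta<1$ and $N_n=e^{t_n}$. For almost every $z$, the set of $n$ for which*
$$|p+\mathbf q\cdot F(z)|\le\beta/N_n,\qquad |q_i|\le\beta N_n^{r_i}\quad(1\le i\le d)$$
*has no nonzero integer solution has a positive density. This density depends only on $\beta$ and $d$.*

For unequal weights, [S4, SY1] give infinitely many such $n$. We obtain no rate of convergence, and we do not address the question in [SW] about friendly measures.

### 1.3. Method

The idea of [LY] is to avoid the structure of $G$ by using a rigidity property of representations of $H$. Lemma 5.1 there says the following for $\mathrm{SL}_2$: if a vector and a nontrivial unipotent translate of it both lie in $V^{\le0}$, then their zero-weight components differ only by the Weyl element. So the neutral component cannot drift.

Lemma 3.1 below is a version of this principle for all semisimple groups. We apply it to rescaled pieces of the curve. Away from finitely many critical scales, it gives an element of $H$ that turns every vector bounded on an interval into a vector bounded on a much longer interval. A packing argument then shows that these scales contribute nothing. The critical scales are handled by a law of large numbers.

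The division into a martingale part and a Borel–Cantelli part comes from [SW], where there is one critical scale. The proof of unipotent invariance follows [CE, Shi, SW]. Linearization is due to Dani and Margulis [DM], polynomial approximation on shrinking intervals comes from [S2], and the use of Kempf's theory for curves comes from [PY].

## 2. Tools

In this section $G$ is connected and $X=G/\Gamma$. A subset of a vector space is *locally finite* if its bounded subsets are finite. We write $\|w\|_J=\sup_{s\in J}\|w(s)\|$. For statements $S_n$, we write $\operatorname{freq}(S_n)$ for the upper density of $\{n:S_n\text{ holds}\}$.

### 2.1. Unipotent flows

For a Lie subgroup $L$, let $v_L\in\bigwedge\mathfrak g$ be the wedge of a basis of its Lie algebra. We use the following results of [R1, R2] and [DM, §§2–3].

**(R)** There is a countable family $\mathcal H$ of closed connected subgroups of $G$ with these properties.

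- For $L\in\mathcal H$, the group $L\cap\Gamma$ is a lattice in $L$, the set $L\Gamma$ is closed, and $\Gamma v_L$ is locally finite.
- For every Ad-unipotent one-parameter group $U$ and every $g\in G$, there is $L\in\mathcal H$ such that $g^{-1}Ug\subset L$ and the $U$-orbit of $g\Gamma$ equidistributes in $gL\Gamma/\Gamma$.

### 2.2. Polynomials

Let $p\neq0$ be a polynomial of degree at most $D$ with values in a normed space, and let $J$ be an interval. The following standard facts hold with constants depending only on $D$.

- (Remez) $|\{s\in J:\|p(s)\|\le\eta\|p\|_J\}|\le C\eta^{1/D}|J|$.
- (Markov) $\|p'\|_J\le C\|p\|_J/|J|$.
- (Doubling) $\|p\|_{J'}\le C\|p\|_J$ if $J\subset J'$ and $|J'|=2|J|$.
- For $s\in J$, the largest coefficient of $r\mapsto p(s+|J|r)$ is comparable to $\|p\|_J$.

### 2.3. A law of large numbers

A dyadic interval of *generation* $k$ has length $2^{-k}$. Let $Q_k(s)$ be the one containing $s$, and let $\mathbb E_kF(s)$ be the mean of $F$ on it.

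**Lemma 2.1.** *Let $\theta>0$, and let $k_n\le k_n'$ be integers, both equal to $\theta t_n+O(\sqrt n)$. If $F_n$ are uniformly bounded measurable functions on $[0,1]$, then*
$$\frac1N\sum_{n\le N}(\mathbb E_{k_n'}F_n-\mathbb E_{k_n}F_n)\to0\quad\text{almost everywhere}.$$
*In particular, suppose $S_n$ is a union of intervals of generation $k_n'$ that fills at most a fraction $\eta$ of each interval of generation $k_n$. Then $\operatorname{freq}(s\in S_n)\le\eta$ for almost every $s$.*

*Proof.* If $n,n'\le N$ and $|n-n'|>C\sqrt N$, the corresponding ranges of generations are disjoint, so the two summands are orthogonal. The average therefore has squared $L^2$ norm $O(N^{-1/2})$. This is summable along $N=j^4$. Boundedness of the summands extends the convergence to all $N$. ∎

### 2.4. Heights

**Lemma 2.2.** *There are a representation $\mathcal V$ of $G$, a $\Gamma$-invariant locally finite set $\Delta_0\subset\mathcal V\setminus\{0\}$ and a constant $C_0\ge1$ with the following properties. Put*
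$$X_M=\{g\Gamma:\|gv\|\ge1/M\text{ for all }v\in\Delta_0\},\qquad M\ge1.$$

**(H1)** *$X_M$ is compact.*

**(H2)** *If $g\Gamma\in X_M$ and $R\ge1$, then $\#\{v\in\Delta_0:\|gv\|\le R\}\le C(RM)^C$.*

**(H3)** *For each $D$ there are $C,\alpha>0$ as follows. Let $\psi$ be a continuous map from the $C_0$-fold dilate of an interval $J$ to $G$. Let $0<\rho\le1$. Suppose that, for every $v\in\Delta_0$, the function $\|\psi(\cdot)v\|$ is within a factor $2$ of the norm of a polynomial of degree at most $D$, and $\|\psi v\|_J\ge\rho$. Then*
$$|\{s\in J:\psi(s)\Gamma\notin X_M\}|\le C\rho^{-1}M^{-\alpha}|J|.$$

*Proof.* Let $S$ be the adjoint group of $\mathfrak g$ modulo its largest amenable ideal. The image of $\Gamma$ in $S$ is a lattice, and $\Gamma$ meets the kernel cocompactly [BQ, Lemma 6.1]. Decomposing into irreducible lattices [Rag, Theorem 5.22] gives a proper equivariant map $X\to\prod S_i/\Gamma_i$.

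It suffices to treat each noncompact $S_i/\Gamma_i$, and then take the direct sum of the representations and the union of the sets. Changing norms affects only the constants.

*Higher rank.* By Margulis' arithmeticity theorem [Ma], $\operatorname{Ad}\Gamma_i$ preserves a lattice $\mathbb Z^N$ in the Lie algebra of $S_i$. The resulting map to $\mathrm{SL}_N(\mathbb R)/\mathrm{SL}_N(\mathbb Z)$ is proper. Let $\Delta_0$ consist of the wedges of bases of nonzero primitive subgroups of $\mathbb Z^N$.

Then (H1) is Mahler's criterion. A unimodular lattice with shortest vector of length at least $1/M$ has a basis matrix $b$ with $\|b^{\pm1}\|\le CM^C$, which gives (H2).

Under the assumptions of (H3), [KM, Theorem 5.2] bounds by $C(\eta/\rho)^{1/D}|J|$ the measure of the set where the lattice has a nonzero vector shorter than $\eta$. Outside $X_M$, Minkowski's theorem supplies such a vector with $\eta=CM^{-1/N}$. This gives (H3).

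*Rank one.* For each cusp, take the wedge of a basis of the corresponding nilradical. Let $\Delta_0$ be the union of the $\Gamma_i$-orbits of these vectors. Use a norm invariant under a maximal compact subgroup. Then $\log\|gv\|$ is a positive multiple of a Busemann function.

By [GR], we can scale the vectors so that the horoballs $\{\|gv\|<1\}$, for $v\in\Delta_0/\pm$, are disjoint and have cocompact complement. This gives (H1). The horoballs counted in (H2) contain disjoint unit balls within distance $C\log R+2$ of one point, so comparing volumes gives (H2).

For (H3), the sets $\{s\in J:\|\psi(s)v\|<\rho\}$, for $v\in\Delta_0/\pm$, are disjoint. On each component of such a set, the supremum of $\|\psi v\|$ equals $\rho$. Apply Remez's inequality on each component and sum. ∎

## 3. Neutral components do not drift

We use Kempf's theorem [Ke, §4] in the following form. Let a connected reductive $\mathbb R$-group act linearly, and let $e$ be a real vector. Then some cocharacter defined over $\mathbb R$ takes $e$, in the limit, into the unique closed complex orbit in the closure of its complex orbit.

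**Lemma 3.1.** *Let $V$ be a representation of $H$. Let $W_0,\dots,W_D$ be subspaces with $W_j\subset W_0$, and let $\mathcal W=\bigoplus_jW_jr^j$, a space of $V$-valued polynomials in $r$. Suppose that*
$$\Phi(p_1(r),\dots,p_N(r))\ \text{ is independent of }r$$
*for all $N$, all $p_1,\dots,p_N\in\mathcal W$ and all $H$-invariant polynomials $\Phi$ on $V^N$. Then $H$ has a one-parameter subgroup $(h_\ell)$ such that, for $\ell\ge0$,*
$$\|h_\ell|_{W_0}\|\le C,\qquad\|h_\ell|_{W_j}\|\le C2^{-D\ell}\quad(j\ge1).$$

Thus every curve in $\mathcal W$ lies in the non-expanding subspace of $h_\ell$ and has constant neutral component.

*Proof.* Let $\mathbf H$ be the Zariski closure of the image of $H$ in $\mathrm{GL}(V_{\mathbb C})$. Since $H$ is semisimple, it maps onto $\mathbf H(\mathbb R)^\circ$. Let $e=(e_1,\dots,e_N)\in V^N$ be a basis of $W_0$. By Kempf's theorem there is a one-parameter subgroup $(h_\ell)$ of $H$, diagonalizable on $V$, such that $e^0=\lim_{\ell\to\infty}h_\ell e$ exists and has closed $\mathbf H$-orbit.

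Let $w=\sum c_ie_i\in W_j$ with $j\ge1$. Then $h_\ell w\to w^0=\sum c_ie_i^0$. Applying the hypothesis to $(e_1,\dots,e_N,r^jw)$ shows that all invariants agree at $(e,w)$ and $(e,0)$. They therefore agree at the limits $(e^0,w^0)$ and $(e^0,0)$.

Both limits have closed orbits, because these orbits are images of $\mathbf He^0$ under equivariant linear embeddings. Invariants separate closed orbits, so the two orbits coincide. Hence $w^0=0$.

So $h_\ell$ is bounded on $W_0$ and contracts each $W_j$, $j\ge1$, exponentially. Rescale $\ell$ to obtain the stated rate. ∎

## 4. Critical scales

In §§4–6 we assume that $G$ is connected, $0\ne\mathfrak h\subset\mathfrak g$, and $H\Gamma$ is dense in $G$. The curve $\varphi$ is expanding and is defined on a neighbourhood of $[0,1]$. Put
$$g_n(s)=a_{t_n}\varphi(s),\qquad y_n(s)=g_n(s)\Gamma .$$
We often write $t$ for $t_n$. Estimates involving $n$ are asserted for large $n$. Note that $\sqrt n=o(t_n)$.

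### 4.1. Parameters

Let $V=\mathcal V\oplus\bigwedge\mathfrak g$, and write $V=V^H\oplus V'$ as a representation of $H$. Choose an inner product making $V^H$ and the spaces $V'_\lambda$ orthogonal. Norms of group elements are operator norms on $V$. Let $\lambda_+$ be the least positive weight of $V$, and $\Lambda$ the largest absolute value of a weight.

For almost every $s$ there is an integer $q\ge1$ such that
$$\sum_{j\le q}\|\pi_+\varphi^{(j)}(s)v\|\ge\|v\|/q\qquad(v\in V').\tag{1}$$
We fix $q$ and consider only points satisfying (1). Put $\varepsilon=\lambda_+/(8q)$, and choose $D\ge q$ with $\varepsilon D\ge2\Lambda+2$.

Let $\tau_s(\sigma)$ be the Taylor polynomial of degree $D$ of $\sigma\mapsto\varphi(s+\sigma)\in\operatorname{End}V$. For large $t$, all $v\in V$, all $|\sigma|\le2^{-\varepsilon t}$ and all $b\in H$ with $\|b^{\pm1}\|\le2^{t/2}$,
$$\|ba_t\varphi(s+\sigma)v-ba_t\tau_s(\sigma)v\|\le2^{-t}\|ba_t\varphi(s+\sigma)v\|.\tag{2}$$
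Indeed, $1-\tau_s(\sigma)\varphi(s+\sigma)^{-1}=O(|\sigma|^{D+1})$, and conjugation by $ba_t$ multiplies norms by at most $2^{(2\Lambda+1)t}$. The error in (2) is relative, so it gives the polynomial hypothesis of (H3) whenever we need it below.

Let $\mathcal P$ be the space of $V$-valued polynomials of degree at most $D$, and put
$$\mathcal J(s)=\{\tau_sv:v\in V\}\subset\mathcal P,\qquad(T_{t,k}p)(r)=a_tp(2^{-k}r).$$
A fixed basis of $V$ gives a Plücker vector $\omega(s)\in\bigwedge^{\dim V}\mathcal P$ of $\mathcal J(s)$, smooth in $s$. The operators $T_{t,k}$ are simultaneously diagonalizable, so
$$T_{t,k}\,\omega(s)=\sum_{\chi\in\Omega}2^{\chi(t,k)}\omega_\chi(s),$$
where $\Omega$ is a finite set of linear forms $\chi(t,k)=\lambda t-jk$ with $j\in\mathbb Z$.

Choose $3\varepsilon=\theta_1<\dots<\theta_\nu$ with $\theta_\nu>\Lambda$. Include every $\theta>3\varepsilon$ at which $\chi(1,\theta)=\chi'(1,\theta)$ for distinct $\chi,\chi'\in\Omega$. For each $n$ put
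$$k_0=\lceil2\varepsilon t\rceil,\qquad k_i^-=\lfloor\theta_it-\sqrt n\rfloor,\qquad k_i^+=\lceil\theta_it+\sqrt n\rceil .$$
We use the following terms.

- A *block* is a dyadic interval of generation $k_0$.
- *Window $i$* is the range of generations $k_i^-<k<k_i^+$.
- *Gap $i$*, for $i<\nu$, is the range $k_i^+\le k\le k_{i+1}^-$.

Two estimates control the extreme scales. Let $b\in H$ satisfy $\|b^{\pm1}\|\le2^{\sqrt n}$. If $s$ satisfies (1), $k_0\le k\le k_1^+$ and $v=v^H+v'$, then
$$\|bg_nv\|_{Q_k(s)}^2\ge\|v^H\|^2+2^{\lambda_+t/2}\|v'\|^2.\tag{3}$$
This follows from (2), because some coefficient of $T_{t,k}\tau_sv'$ has norm at least $c2^{\lambda_+t-qk}\|v'\|\ge c2^{\lambda_+t/2}\|v'\|$.

If $s,s'$ lie in one interval of generation $k_\nu^-$, then uniformly in $v$,
$$\|bg_n(s')v-bg_n(s)v\|\le o(1)\|bg_n(s)v\|.\tag{4}$$
This holds because $\|g_n'g_n^{-1}\|=O(2^{\Lambda t})$ and $\theta_\nu>\Lambda$.

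Write $\varphi'\varphi^{-1}=\sum_\lambda Y_\lambda$ with $Y_\lambda(s)\in\mathfrak h_\lambda$. Call $s\in(0,1)$ *regular* if it satisfies (1), and each function $\omega_\chi$ or $Y_\lambda$ that vanishes at $s$ does so to infinite order. Zeros of finite order are isolated, so the second condition excludes only countably many points.

At a regular point $s$, some $Y_\lambda(s)$ with $\lambda>0$ is nonzero. Otherwise, take $v=\operatorname{Ad}(\varphi(s)^{-1})A\in V'$. All derivatives of $\varphi(\cdot)v$ at $s$ would lie in $V^{\le0}$, contradicting (1). Let $m(s)>0$ be the largest $\lambda$ with $Y_\lambda(s)\ne0$.

### 4.2. Extending bounds within a gap

**Lemma 4.1.** *Let $s_0$ be regular and $i<\nu$. There are $c_1>0$ and a subspace $\mathcal W\subset\mathcal P$ satisfying the hypotheses of Lemma 3.1 such that, for large $t$,*
$$\operatorname{dist}(T_{t,k}\mathcal J(s),\mathcal W)\le C(s_0)2^{-u}\tag{5}$$
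*whenever $|s-s_0|\le2^{-\varepsilon t}$, $1\le u\le c_1t$ and $\theta_it+u\le k\le\theta_{i+1}t-u$. The distance is taken in the Grassmannian.*

*Proof.* Take $c_1\le\varepsilon$ small. In the stated range, distinct forms in $\Omega$ differ by at least $u$, and their order is independent of $(t,k)$. Let $\chi$ be the largest form with $\omega_\chi(s_0)\ne0$. The components belonging to larger forms vanish to infinite order at $s_0$, so at $s$ they are $O(2^{-Nt})$ for every $N$. Hence
$$2^{-\chi(t,k)}T_{t,k}\,\omega(s)=\omega_\chi(s_0)+O(2^{-u}).$$
Thus $\omega_\chi(s_0)$ is a limit of decomposable vectors, and it defines a subspace $\mathcal W$ satisfying (5). It is an eigenvector of every $T_{0,k}$, so $\mathcal W=\bigoplus W_jr^j$.

Now take $k=\theta t$ with $\theta_i<\theta<\theta_{i+1}$, and let $t\to\infty$. Given $p\in\mathcal W$, choose $v_t$ with $T_{t,k}\tau_{s_0}v_t\to p$. By (2),
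$$a_t\varphi(s_0+2^{-k}r)v_t\to p(r)\quad\text{locally uniformly in }r.$$
An $H$-invariant polynomial, evaluated on a tuple of such curves, is independent of $r$. This property passes to the limit.

Finally, apply (2) and (5) at $s=s_0+2^{-k}r_0$. They show that $T_{t,k}\tau_sv_t\to p(r_0+\cdot)$ and that this limit lies in $\mathcal W$. So $\mathcal W$ is invariant under translation, hence under differentiation. Therefore $W_j\subset W_0$. ∎

**Proposition 4.2.** *Let $s_0$ be regular and $i<\nu$. There is a one-parameter subgroup $(h_\ell)$ of $H$, with $\|h_\ell^{\pm1}\|\le C2^{C\ell}$ for $\ell\ge0$, that has the following property for large $n$.*

*Let $J$ be a dyadic interval in the block of $s_0$, with generation in gap $i$. Let $0\le\ell\le n^{1/3}$ be an integer, and let $J^{(\ell)}\supset J$ be the dyadic interval of length $2^\ell|J|$. Then*
$$\|h_\ell g_nv\|_{J^{(\ell)}}\le C\|g_nv\|_J\qquad\text{for all }v\in V.\tag{6}$$

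*Proof.* Apply Lemma 3.1 to the space $\mathcal W$ of Lemma 4.1. Let $k$ be the generation of $J$, choose $s\in J$, and put $p=T_{t,k}\tau_sv$. By (2), the coefficients of $p$ are $O(\|g_nv\|_J)$. By (5) with $u=\sqrt n$, it differs from an element of $\mathcal W$ by $O(2^{-\sqrt n}\|g_nv\|_J)$. So for $|r|\le2^\ell$,
$$\|h_\ell p(r)\|\le C(1+2^{C\ell-\sqrt n})\|g_nv\|_J.$$
The interval $J^{(\ell)}$ lies in the same block as $J$. Applying (2) with $b=h_\ell$ gives (6). ∎

The regular points are a countable union of sets $E$ on which $m(s)$ equals a constant $m$, and on which the constants and the threshold for $n$ in Proposition 4.2 are uniformly bounded. **Fix one such $E$.** We do not need $E$ to be measurable: "almost every $s\in E$" means all $s\in E$ outside a null set.

For each $n$ and each block $Q$ meeting $E$, choose $s_Q\in Q\cap E$. For $s\in Q$, let $b_{n,i,\ell}(s)$ be the element $h_\ell$ attached to $(s_Q,i)$. On the other blocks let it be the identity.

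## 5. Gaps contribute nothing

Let $\Delta\subset V$ be $\Gamma$-invariant and locally finite. By (H1),
$$\mathcal N_\Delta(R,M)=\sup_{g\Gamma\in X_M}\#\{v\in\Delta:\|gv\|\le R\}<\infty .$$
Call a dyadic interval $J$ an *$R$-crossing* for $v$ if
$$\|g_nv\|_J\le R\quad\text{and}\quad\operatorname{diam}(g_n(J)v)\ge1/R.$$
Let $B_{n,i}(\Delta,R)$ be the union of the $R$-crossings, for vectors of $\Delta$, that have generation in gap $i$ and lie in blocks meeting $E$.

**Lemma 5.1 (packing).** *For $1\le R\le2^{\sqrt n}$, $M\ge1$ and integers $0\le\ell\le n^{1/3}$,*
$$\big|\{s\in B_{n,i}(\Delta,R):b_{n,i,\ell}(s)y_n(s)\in X_M\}\big|\le CR^2\,2^{-\ell}\,\mathcal N_\Delta(CR,CM^C).$$

*Proof.* Fix a block $Q$ meeting $E$, and let $h$ be the value of $b_{n,i,\ell}$ on it. For $v\in\Delta$, consider its $R$-crossings in $Q$ that have generation in gap $i$ and contain a point with $hy_n(s)\in X_M$. Let $\mathcal C_v$ be the family of maximal ones. They are disjoint.

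We claim that $\#\mathcal C_v\le CR^2$. By (2), a single polynomial $p$ of degree at most $D$ satisfies $\|p\|_J\le2R$ and $\operatorname{diam}p(J)\ge1/(2R)$ for all $J\in\mathcal C_v$. Each coordinate of $p$ has at most $D$ intervals of monotonicity. Its total variation on $\{\|p\|\le2R\}$ is therefore at most $4DR$. This proves the claim.

Let $J\in\mathcal C_v$. The interval $J^{(\ell)}$ contains a point with $hy_n(s)\in X_M$, so (H3) applies to it with $\rho=1/M$. Hence $hy_n(s)\in X_{M'}$ on at least half of $J^{(\ell)}$, where $M'=CM^C$. Together with (6), this gives
$$2^{\ell-1}|J|\le\big|\{s\in Q:hy_n(s)\in X_{M'},\ \|hg_n(s)v\|\le CR\}\big|.$$
The sum of the right side over $v\in\Delta$ is at most $\mathcal N_\Delta(CR,M')|Q|$. Now sum over $J\in\mathcal C_v$, over $v$ and over $Q$. ∎

**Proposition 5.2 (no escape of mass).** *Let $b_n:[0,1]\to H$ be constant on blocks, with $\|b_n^{\pm1}\|\le2^{n^{1/4}}$ for large $n$. For almost every $s\in E$,*
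$$\lim_{M\to\infty}\operatorname{freq}\big(b_n(s)y_n(s)\notin X_M\big)=0 .$$

*Proof.* Choose $0<\rho_0\le1$ below the norms of all vectors in $\Delta_0$. Put $R_n=4^{n^{1/4}}$ and $\ell=\lfloor n^{1/3}\rfloor$.

By (3), we may apply (H3) with $\rho=\rho_0$ to $b_{n,i,\ell}\,g_n$ on each block meeting $E$. Combine this with Lemma 5.1 and (H2), taking $M=R=R_n$. We get
$$|B_{n,i}(\Delta_0,R_n)|\le CR_n^{-\alpha}+CR_n^C2^{-\ell}.$$
This is summable in $n$. So almost every $s$ lies in only finitely many of these sets.

Define
$$\mathcal A_n(k,\rho)=\{s:\|b_ng_nv\|_{Q_k(s)}<\rho\text{ for some }v\in\Delta_0\},$$
and put $d_i^\pm(\rho)=\operatorname{freq}(s\in\mathcal A_n(k_i^\pm,\rho))$. By (3), $d_1^-(\rho)=0$ for $s\in E$ and $\rho\le\rho_0$. We prove two inequalities, valid for almost every $s\in E$ and all rational $\rho,\rho'\in(0,1)$.

*Across a window:* $d_i^+(\rho')\le d_i^-(\rho)+C\rho^{-1}(\rho')^\alpha$.

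The set $\mathcal A_n(k_i^+,\rho')\setminus\mathcal A_n(k_i^-,\rho)$ is a union of intervals of generation $k_i^+$. By (H3), it fills at most a fraction $C\rho^{-1}(\rho')^\alpha$ of each interval of generation $k_i^-$. Apply Lemma 2.1.

*Across a gap:* $d_{i+1}^-(\rho/2)\le d_i^+(\rho)$.

Suppose $s\in\mathcal A_n(k_{i+1}^-,\rho/2)\setminus\mathcal A_n(k_i^+,\rho)$, and let $v$ witness the first membership. Let $J$ be the smallest dyadic interval containing $s$ with $\|b_ng_nv\|_J\ge\rho$. Its generation lies in gap $i$. By doubling, $\|b_ng_nv\|_J\le C\rho$. Also $\operatorname{diam}(b_ng_n(J)v)\ge\rho/2$. The bound on $b_n^{\pm1}$ shows that $J$ is an $R_n$-crossing for large $n$. So this situation occurs for only finitely many $n$.

By induction on $i$, we get $d_\nu^-(\rho)\to0$ as $\rho\to0$. By (4), $b_n(s)y_n(s)\notin X_M$ implies $s\in\mathcal A_n(k_\nu^-,2/M)$. ∎

We can now treat any $\Delta$, with no quantitative bound on $\mathcal N_\Delta$. This is what allows $G$ and $\Gamma$ to be arbitrary.

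**Proposition 5.3.** *For fixed $\Delta$, $R$ and $i$, almost every $s\in E$ satisfies $\operatorname{freq}(s\in B_{n,i}(\Delta,R))=0$.*

*Proof.* Take $b_n=b_{n,i,\ell}$ with $\ell=\lfloor n^{1/5}\rfloor$. For each integer $M$, the bounds in Lemma 5.1 are summable in $n$. Hence almost surely
$$\operatorname{freq}(s\in B_{n,i}(\Delta,R))\le\operatorname{freq}(b_n(s)y_n(s)\notin X_M).$$
Let $M\to\infty$ and apply Proposition 5.2. ∎

## 6. Limit measures

Let $\mathcal M_s$ be the set of limit points of the measures $\frac1N\sum_{n\le N}\delta_{y_n(s)}$. By Proposition 5.2 with $b_n=1$, these measures are tight for almost every $s\in E$. Then $\mathcal M_s$ is a compact set of probability measures.

Put $Y=Y_m$ and $U_s=\exp(\mathbb RY(s))$. Since $m>0$, this group is Ad-unipotent.

**Lemma 6.1.** *For almost every $s\in E$, every $\mu\in\mathcal M_s$ is $U_s$-invariant.*

*Proof.* We have $g_n'g_n^{-1}=\sum2^{\lambda t}Y_\lambda$. At $s\in E$, the terms with $\lambda>m$ vanish to infinite order. Rescaling this differential equation gives
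$$g_n(s+r2^{-mt})g_n(s)^{-1}\to\exp(rY(s)),\tag{7}$$
locally uniformly in $r$.

For $f\in C_c(X)$ and $r\in\mathbb R$, put $F_n(\sigma)=f(y_n(\sigma+r2^{-mt}))-f(y_n(\sigma))$. Let $k_n=\lfloor mt-\sqrt n\rfloor$ and $k_n'=\lceil mt+\sqrt n\rceil$. A change of variable gives $\mathbb E_{k_n}F_n=O(2^{-\sqrt n})$. By (7),
$$\mathbb E_{k_n'}F_n(s)=f(\exp(rY(s))y_n(s))-f(y_n(s))+o(1).$$
Apply Lemma 2.1 for rational $r$ and a countable dense set of functions $f$. ∎

For $L\in\mathcal H$ define the *tube*
$$\mathcal T_L(s)=\{g\Gamma:Y(s)\wedge gv=0\text{ for some }v\in\Gamma v_L\}.$$
It is the image in $X$ of $\{g:g^{-1}U_sg\subset L\}$.

**Proposition 6.2.** *For almost every $s\in E$, the following holds for each $L\in\mathcal H$ that is not normal in $G$. If all measures in $\mathcal M_s$ vanish on all tubes $\mathcal T_{L'}(s)$ with $\dim L'<\dim L$, then they all vanish on $\mathcal T_L(s)$.*

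*Proof.* Put $\Delta=\Gamma v_L$. No $v\in\Delta$ is fixed by $H$. Otherwise, density of $\Gamma H$ would give $Gv\subset\Delta$. Then the connected group $G$ would fix $v$, and $L$ would be normal.

Fix rational $R,\delta,\kappa>0$, with $\kappa$ small in terms of $D$. On $\bigwedge\mathfrak g$ use the norm
$$|w|_s=\max(\|w\|/R,\ \|Y(s)\wedge w\|/\delta).$$
Define an open set and a closed set in $X$:
$$O_s=\{g\Gamma:|gv|_s<\kappa/2\text{ for some }v\in\Delta\},$$
$$\Sigma_s=\{g\Gamma:|gv|_s,|gv'|_s\le2\text{ for some }v,v'\in\Delta,\ v'\ne\pm v\}.$$

**Step 1.** We show that for almost every $s\in E$,
$$\operatorname{freq}(y_n(s)\in O_s\setminus\Sigma_s)\le C\kappa^{1/D},\tag{8}$$
with $C$ independent of $R,\delta,\kappa$.

On a block $Q$ meeting $E$, write $|\cdot|=|\cdot|_{s_Q}$. For large $n$, this norm is within a factor $2$ of $|\cdot|_s$ for all $s\in Q$. The relative errors in (2) and (4) are also $o(1)$ in this norm.

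Call $s\in E$ *marked* if $y_n(s)\in O_s\setminus\Sigma_s$. For a marked point there is $v_s\in\Delta$ with
$$|g_n(s)v_s|\le\kappa,\qquad|g_n(s)v|>1\quad\text{for }v\in\Delta\setminus\{\pm v_s\}.$$
Let $J_s$ be the largest dyadic subinterval of the block that contains $s$ and on which $|g_nv_s|\le1$. By (4), it exists and has generation at most $k_\nu^-$.

Its generation exceeds $k_1^-$. Otherwise, (3) would give $\|v_s\|\le R$ and would bound the $V'$-component of $v_s$ by $R2^{-\lambda_+t/4}$. This is impossible for large $n$, because $\Delta$ is locally finite and contains no $H$-fixed vector.

If $J_s\subset J_{s'}$, then $|g_n(s)v_{s'}|\le1$. Hence $v_{s'}=\pm v_s$, and maximality gives $J_s=J_{s'}$. So the distinct intervals $J_s$ are disjoint, and each determines its vector up to sign.

By maximality and doubling, $\sup_{J_s}|g_nv_s|\ge c_D$, where $c_D>0$ depends only on $D$. Take $\kappa<c_D/2$. Then $J_s$ is an $R'$-crossing for some $R'$ independent of $n$. By Proposition 5.3, we may discard the $n$ for which the generation of $J_s$ lies in a gap.

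It remains to treat each window $i$. Fix $j$ with $2^{-j}\le\kappa$. Let $S_n$ be the union of the intervals of generation $k_i^++j$ containing a marked point $s$ for which $J_s$ has generation in window $i$.

For such a $J_s$, Markov's inequality and (2) give $|g_nv_s|\le C\kappa$ on $S_n\cap J_s$. Remez's inequality then gives $|S_n\cap J_s|\le C\kappa^{1/D}|J_s|$. By disjointness, $S_n$ fills at most this fraction of every interval of generation $k_i^-$. Lemma 2.1, summed over the windows, proves (8).

**Step 2.** Fix $s$ for which tightness holds and (8) holds for all rational parameters. For fixed $R$, the sets $\Sigma_s$ decrease as $\delta\to0$.

Let $g\Gamma$ lie in their intersection. By local finiteness, there are $\gamma_1,\gamma_2\in\Gamma$ with $\gamma_1v_L\ne\pm\gamma_2v_L$ and $g^{-1}U_sg\subset L_j:=\gamma_jL\gamma_j^{-1}$ for $j=1,2$. We have $L_1\ne L_2$, since local finiteness allows an element of $\Gamma$ to multiply $v_L$ only by $\pm1$.

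The closure of $U_sg\Gamma$ lies in both closed sets $gL_j\Gamma$. So the connected group $L'$ given by (R) lies in $L_1\cap L_2$. Hence $g\Gamma\in\mathcal T_{L'}(s)$ with $\dim L'<\dim L$.

By hypothesis, the intersection is therefore null for every measure in $\mathcal M_s$. Since $\mathcal M_s$ is compact and the sets $\Sigma_s$ are closed,
$$\operatorname{freq}(y_n(s)\in\Sigma_s)\le\sup_{\mu\in\mathcal M_s}\mu(\Sigma_s)\to0\qquad(\delta\to0).$$
Since $O_s$ is open, $\mu(O_s)\le\operatorname{freq}(y_n(s)\in O_s)$ for $\mu\in\mathcal M_s$. Letting $\delta\to0$ in (8) now gives
$$\mu\{g\Gamma:Y(s)\wedge gv=0,\ \|gv\|<\kappa R/2\text{ for some }v\in\Delta\}\le C\kappa^{1/D}.$$
Let $R\to\infty$ and then $\kappa\to0$. ∎

## 7. Proof of Theorem 1

The continuous average follows from the case $t_n=n$, applied to the function $y\mapsto\int_0^1f(a_ty)\,dt$. We prove the discrete statement by induction on $\dim G$.

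By Ratner's orbit closure theorem, we may assume that $G$ is connected and $Hx$ is dense. Conjugating $\Gamma$, we may assume $x=\Gamma$. The expanding property passes to quotients of $H$, so we may assume $\mathfrak h\subset\mathfrak g$. If $\mathfrak h=0$, then $X$ is a point. Otherwise, after restricting and rescaling the parameter interval, we are in the setting of §§4–6. It suffices to treat almost every $s$ in each of the countably many sets $E$, for each $q$.

Among the normal subgroups in $\mathcal H\cup\{G\}$ that contain $U_s$, choose $L_0$ of least dimension. Normal members of $\mathcal H$ of smaller dimension have empty tubes. By Proposition 6.2 and induction on $\dim L$, every $\mu\in\mathcal M_s$ vanishes on all tubes $\mathcal T_L(s)$ with $\dim L<\dim L_0$.

For $y$ outside these tubes, $\overline{U_sy}$ has dimension at least $\dim L_0$ and lies in the closed orbit $L_0y$. By (R), the orbit $U_sy$ equidistributes with respect to the $L_0$-invariant probability measure $m_y$ on $L_0y$. Lemma 6.1 and dominated convergence give
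$$\mu=\int m_y\,d\mu(y).$$

The measure $m_y$ depends only on the image of $y$ in $G/L_0\Gamma$. This space is a quotient of $G/L_0$ by a lattice, and $\dim G/L_0<\dim G$. There are only countably many possibilities for $L_0$. So by induction, for almost every $s$, the measure $\mu$ projects to Haar measure on $G/L_0\Gamma$. The displayed formula shows that $\mu$ is Haar measure on $X$. This proves the convergence.

For the converse, suppose $V^H=0$, $v\ne0$ and $\varphi(I)v\subset V^{\le0}$. Let $G=\mathrm{SL}(V)$, and let $x$ be a unimodular lattice containing $v$. For each $s$, the vectors $a_t\varphi(s)v$ converge to some $w$.

If $w=0$, the trajectory diverges. Otherwise every limit measure is supported on the closed set of lattices containing $w$. If such a probability measure were $H$-invariant, each lattice in its support would contain $Hw$. This is impossible, because $Hw$ is connected and is not a point. ∎

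## 8. Proofs of the corollaries

For an $\mathbb R$-diagonalizable $Z\in\mathfrak h$, let $P_Z$ be the parabolic subgroup of elements $h$ for which $\exp(tZ)h\exp(-tZ)$ stays bounded as $t\to+\infty$. Put $P=P_A$. It preserves $V^{\le0}$ in every representation. Let $B$ be the Killing form.

The following dichotomy is essentially that of [PY]. We include a proof, which also covers irrational weights.

**Proposition 8.1.** *Let $H$ be simple with finite centre, and let $\varphi$ be analytic and not expanding. Then one of the following holds.*

*(a) There is an $\mathbb R$-diagonalizable $Z\ne0$ with this property: for each $s$ there are commuting elements $Z_s\in\operatorname{Ad}(P_Z)Z$ and $A_s\in\operatorname{Ad}(\varphi(s)^{-1}P)A$ with $B(Z_s,A_s)\ge0$.*

*(b) $\varphi(I)\subset PFg$, where $g\in H$ and $F$ is a proper closed connected subgroup containing $(a_t)$. Moreover $F$ is stable under a Cartan involution sending $A$ to $-A$, so it is reductive.*

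*Proof.* Take $V$ with $V^H=0$ and $v\ne0$ with $\varphi(I)v\subset V^{\le0}$.

*Suppose $Hv$ is closed.* Choose a Cartan decomposition $\mathfrak h=\mathfrak k\oplus\mathfrak m$ with $A\in\mathfrak m$, and a $K$-invariant inner product for which $\mathfrak m$ acts symmetrically. Let $v_0=gv$ have least norm in $Hv$. Write $\varphi(s)g^{-1}\in Pk(s)$ with $k(s)\in K$ continuous.

The vector $k(s)v_0$ lies in $V^{\le0}$ and has least norm in its orbit, so $a_t$ fixes it. Thus $\operatorname{Ad}(k(s)^{-1})A$ annihilates $v_0$. Let $\mathfrak f$ be the sum of the annihilators of $v_0$ in $\mathfrak k$ and in $\mathfrak m$, and let $F_0\ne H$ be its connected group.

Every $(K\cap F_0)$-orbit in $\mathfrak f\cap\mathfrak m$ meets a fixed maximal abelian subspace, and that subspace contains only finitely many conjugates of $A$. So the continuous path $\operatorname{Ad}(k(s)^{-1})A$ stays in one of these compact orbits. Fixing $s_0$, we get $k(s)\in Z_K(A)k(s_0)F_0$. This gives (b) with $F=k(s_0)F_0k(s_0)^{-1}$.

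*Suppose $Hv$ is not closed.* Then the complex orbit is not closed either [BH, Proposition 2.3]. By [Ke, Lemma 1.1], there is a real equivariant polynomial map from $V$ to another representation whose zero set is the closed orbit in its closure. Replace $v$ by its image. We still have $v\ne0$ and $\varphi(I)v\subset V^{\le0}$, since polynomial maps preserve boundedness. By Kempf's theorem, some real cocharacter now contracts $v$ to $0$.

For $\mathbb R$-diagonalizable $Z$, let $-e(Z)$ be the largest eigenvalue of $Z$ occurring in $v$. Choose $Z\ne0$ maximizing $e(Z)/B(Z,Z)^{1/2}$. The maximum is positive. It is attained because maximal split tori are conjugate and only finitely many sets of weights can occur.

The parabolic groups $P_Z$ and $\varphi(s)^{-1}P\varphi(s)$ share a maximal split torus. Choose $Z_s$ and $A_s$ in its Lie algebra. Then $e(Z_s)=e(Z)$ and $e(A_s)\ge0$, so $e(Z_s+\eta A_s)\ge e(Z)$ for all $\eta>0$. Maximality forces $B(Z_s,A_s)\ge0$. ∎

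For $H=\mathrm{SL}_d(\mathbb R)$, alternative (a) implies:

*(a′) There is a subspace $0\ne W\subsetneq\mathbb R^d$ whose wedge vector $v_W$ satisfies $\pi_+(\varphi(s)v_W)=0$ for all $s$.*

Indeed, write $Z_s=cI-\sum c_j\Pi_j$, where $c_j>0$ and the $\Pi_j$ are spectral projections onto the members $W_j$ of the flag of $P_Z$. Then $B(Z_s,A_s)\ge0$ gives $\operatorname{tr}(A_s|_{W_j})\le0$ for some $j$, and so $\pi_+(\varphi(s)v_{W_j})=0$. By analyticity, one $j$ works for all $s$.

**Proof of Corollary 2.** Let $\mathcal R(s)$ be the span of the first $m$ rows of $\varphi(s)$. Computing the top weight of $\varphi(s)v_W$ shows that (a′) means
$$\dim(\mathcal R(s)\cap W^\perp)\ge\tfrac md\dim W^\perp\quad\text{for all }s.$$
This is containment in a weakly constraining pencil. Alternative (b) is containment in a partial flag subvariety. Both are excluded by hypothesis. ∎

**Proof of Corollary 3.** Write $T^1M=Z_K(A)\backslash H/\Gamma$ with $H$ of rank one, and lift $\psi$ locally to an analytic curve $\varphi$ in $H$. The forward endpoint of $\psi(s)$ is $P\varphi(s)$.

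In case (a), $A_s$ is a positive multiple of $Z_s$, so the endpoint is constant. In case (b), the endpoints lie in the boundary of the proper totally geodesic subspace $K\backslash KFg$. So $\varphi$ is expanding, and Theorem 1 applies. For real hyperbolic space, the expanding property is what L. Yang derives from his $\mathrm{SL}_2$ lemma in [LY, §6]. ∎

**Proof of Corollary 4.** *Analytic curves.* Let $f:I\to\mathbb R^d$ be analytic and not contained in an affine hyperplane. We show that $u\circ f$ is expanding.

Let $1\le k\le d$. Write $w\in\bigwedge^k\mathbb R^{d+1}$ as $e_0\wedge w'+w''$, where $w',w''$ involve only $e_1,\dots,e_d$. With $\iota$ denoting contraction,
$$\pi_+(u(\xi)w)=e_0\wedge(w'+\iota_\xi w'').$$
If this vanishes on $f(I)$, it vanishes for all $\xi$, and so $w=0$. This excludes (a′).

Suppose (b) holds, and let $\mathfrak f$ be the Lie algebra of the subgroup. If $\mathfrak f$ acts reducibly, there are two complementary invariant subspaces. One of them, say $W$, has $\operatorname{tr}(A|_W)\le0$. Then $g^{-1}W$ satisfies (a′), which was excluded. So $\mathfrak f$ acts irreducibly.

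The eigenvalues of $\operatorname{ad}A$ exceed $1$ on the off-diagonal first row, are below $-1$ on the off-diagonal first column, and lie in $(-1,1)$ elsewhere. So $\mathfrak f=\mathfrak f_+\oplus\mathfrak f_-\oplus\mathfrak f_0$ accordingly. The subspace $\mathbb Re_0+\mathfrak f_-e_0$ is invariant, so $\mathfrak f_-$ is the whole column. By the Cartan involution, $\mathfrak f_+$ is the whole row. These generate $\mathfrak{sl}_{d+1}$, a contradiction.

*Smooth curves.* Suppose the first $l$ derivatives of $f$ span $\mathbb R^d$ at $s$. Suppose also that $\pi_+(u(f(\cdot))v)$ vanishes to infinite order there, where $v\in V$ and $V^H=0$. The Taylor series of $f$ is then a formal solution of the polynomial system $\pi_+(u(\xi)v)=0$. Artin's approximation theorem [Ar] gives a convergent solution with the same $l$-jet. That solution lies in no affine hyperplane, so $v=0$ by the analytic case. Thus $u\circ f$ is expanding for every smooth nondegenerate curve $f$.

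*Maps of $e$ variables.* Suppose the derivatives of $F$ of orders $1,\dots,l$ span $\mathbb R^d$ at $z_0$. Put $b=l+1$, take $N>lb^e$, and let
$$\sigma(s)=(s^{N+b},s^{N+b^2},\dots,s^{N+b^e}).$$
Along $\sigma$, the monomials of degree at most $l$ have distinct orders of vanishing, all smaller than those of the monomials of higher degree. So finitely many derivatives of $s\mapsto F(z+\sigma(s))$ span $\mathbb R^d$ at $(z,s)=(z_0,0)$, and hence nearby. Theorem 1 for these curves, together with Fubini's theorem, gives equidistribution for almost every $z$ near $z_0$.

Finally, the system in the corollary has no nonzero solution exactly when $a_{t_n}u(F(z))\mathbb Z^{d+1}$ meets $[-\beta,\beta]^{d+1}$ only at $0$. The set of such lattices is open, contains $\mathbb Z^{d+1}$ and has null boundary. The density is its Haar measure. ∎
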